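\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumptionA}{Assumption}
\renewcommand{\theassumptionA}{A\arabic{assumptionA}}
\newtheorem{assumptionI}{Assumption}
\renewcommand{\theassumptionI}{I\arabic{assumptionI}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathcal Z}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\dd}{\mathsf d}
\newcommand{\one}{\mathbf 1}
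\newcommand{\ih}{\tfrac{i}{\hbar}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\title{\textbf{From many-body Pauli dynamics to the drift-kinetic Vlasov--Poisson
equation in strong non-uniform magnetic fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ electrons with the Pauli kinetic energy and the exact Coulomb
interaction in a magnetic field $\lambda B(x)$ of variable strength and
direction. In the scaling $N=\hbar^{-3}+\lambda\hbar^{-2}$ we prove that the
many-body dynamics converges, for all times, to a drift-kinetic Vlasov--Poisson
equation along the field lines. The result covers $1\ll\lambda\ll N$, the whole
range in which the field is strong and the problem is semiclassical. The magnetic
moment in the limit equation is continuous for $\lambda\ll N^{1/3}$, is quantized
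in Landau levels for $\lambda\sim N^{1/3}$, and vanishes for
$\lambda\gg N^{1/3}$. The initial states need only have bounded energy per
particle and a compactly supported limit profile. Slater determinants of trapped
ground states are included. This is a time-dependent form of magnetic
Thomas--Fermi theory.
\end{abstract}

\noindent\textbf{Keywords:} Drift-kinetic equation $\cdot$ Many-body Pauli
equation $\cdot$ Coulomb interaction $\cdot$ Strong magnetic field $\cdot$ Landau
levels $\cdot$ Mean-field limit $\cdot$ Semiclassical limit

\section{Introduction}

The state of $N$ electrons is a normalized vector in
$\mathfrak h_N=\bigwedge^N\mathfrak h$, where
$\mathfrak h=L^2(\R^3;\mathbb C^2)$. It evolves by
\begin{equation}\label{eq:schr}
 i\hbar\,\partial_t\Psi_{N,t}=H_N\Psi_{N,t},\qquad
 H_N=\sum_{j=1}^N\Big(\tfrac12D_j^2+V(x_j)\Big)+\frac1N\sum_{i<j}W(x_i-x_j).
\end{equation}
Here $W$ has a Coulomb singularity, $\sigma$ is the vector of Pauli matrices, and
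\[
 \Pi=-i\hbar\nabla+\lambda A(x),\qquad D=\sigma\cdot\Pi,\qquad
 D^2=\Pi^2+\hbar\lambda\,\sigma\cdot B,\qquad B=\nabla\times A .
\]
A unit volume holds about $\hbar^{-3}+\lambda\hbar^{-2}$ one-particle states of
bounded energy. The fermionic mean-field scaling therefore determines $\hbar$
from $N$ and $\lambda$ by
\begin{equation}\label{eq:scaling}
 N=\hbar^{-3}+\lambda\hbar^{-2}=\hbar^{-3}(1+\beta_N),\qquad \beta_N:=\hbar\lambda .
\end{equation}
The number $\beta_N|B(x)|$ is the local gap between Landau levels.

In a strong field a particle gyrates rapidly around a field line and slides along
it. It is described by its position $x$, its velocity $u$ in the direction
$b=B/|B|$, and its magnetic moment $\mu\ge0$. The corresponding kinetic equation
is the drift-kinetic Vlasov--Poisson equation
\begin{equation}\label{eq:dk}
 \partial_tF_t+u\,b\cdot\nabla_xF_t
 -b\cdot\nabla_x\big(\mu|B|+V+W*\rho_t\big)\,\partial_uF_t=0 .
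\end{equation}
The term containing $\mu$ is the mirror force. The density $\rho_t$ is the
$x$-marginal of $f_t=F_t\,\nu_\beta$, where $\beta=\lim\beta_N$ and
\[
 \nu_\beta=\frac{|B(x)|}{4\pi^2}\,dx\,du\,n_\beta(d\mu),\qquad
 n_\beta=\begin{cases}
 2\,d\mu, & \beta=0\quad(\lambda\ll N^{1/3}),\\[2pt]
 \frac{\beta}{1+\beta}\big(\delta_0+2\sum_{n\ge1}\delta_{n\beta}\big),
   &0<\beta<\infty\quad(\lambda\sim N^{1/3}),\\[2pt]
 \delta_0, &\beta=\infty\quad(\lambda\gg N^{1/3}).
 \end{cases}
\]
This paper derives \eqref{eq:dk} from \eqref{eq:schr} in all three regimes.

\subsection{Literature Review}

Without a magnetic field, the Vlasov equation was derived from many fermions by
Narnhofer and Sewell \cite{NS} and by Spohn \cite{Spohn} for regular potentials.
Chen, Lee and Liew gave a proof with Husimi measures \cite{CLL}, and Benedikter,
Porta and Schlein derived the Hartree--Fock dynamics \cite{BPS}. For the Coulomb
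potential, the derivation of Hartree--Fock in \cite{PRSS} is conditional on
bounds for its solution. Chong, Lafleche and Saffirio \cite{CLS} treat mixed
states and $|x|^{-a}$ with $a<1/2$; for $a=1$ they need a vanishing time scale or
a cutoff. For classical Coulomb particles, He and Lin have proved the mean-field
limit on a short time interval \cite{HL}.

For a non-constant field of fixed strength, Chen and Stegm\"uller \cite{CS}
derived the magnetic Vlasov equation for spinless fermions and
$W\in W^{2,\infty}$. Their work is our starting point. Chong and You \cite{CY}
pass from magnetic Hartree--Fock to magnetic Vlasov--Poisson, and the step from
$N$ bodies to Hartree--Fock is carried out in \cite{BBMN} for a constant field.
Ben Porat \cite{BP} derives a magnetized pressureless Euler--Poisson equation.

For strong fields the results are mostly static. Lieb, Solovej and Yngvason
\cite{LSY} showed that ground states of heavy atoms are described by magnetic
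Thomas--Fermi theory throughout the semiclassical range. Erd\H os and Solovej
treated non-homogeneous fields \cite{ES97,ES04}, and Fournais and Madsen proved
the convergence of phase-space densities for homogeneous fields \cite{FM}. On the
dynamical side, P\'erice and Rougerie \cite{PR} obtained a gyrokinetic limit from
the two-dimensional Hartree equation in a homogeneous field. For the classical
Vlasov equation, limits of the type \eqref{eq:dk} are studied in \cite{GSR,FR}.

We are not aware of an earlier derivation of a kinetic equation from
\eqref{eq:schr} in a strong non-uniform three-dimensional field, even for smooth
$W$. The theorem below provides one with the exact Coulomb interaction, for pure
states, and on every time interval.

\subsection{Setting and the Main Result}

We write $C_b^\infty$ for the smooth functions that are bounded together with all
their derivatives.

\begin{assumptionA}\label{A1}
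$A$ is smooth, $B\in C_b^\infty(\R^3;\R^3)$, and $\inf|B|>0$.
\end{assumptionA}
\begin{assumptionA}\label{A2}
$V\in W^{2,\infty}(\R^3;\R)$.
\end{assumptionA}
\begin{assumptionA}\label{A3}
$W(x)=\kappa/|x|+W_0(x)$, with $\kappa\in\R$ and an even function
$W_0\in W^{2,\infty}(\R^3;\R)$.
\end{assumptionA}
\begin{assumptionA}\label{A4}
As $N\to\infty$, we have $\lambda\to\infty$, $\lambda/N\to0$ and
$\beta_N\to\beta\in[0,\infty]$.
\end{assumptionA}

By \eqref{eq:scaling}, the condition $\lambda/N\to0$ is equivalent to
$\hbar\to0$. Constants $C$ do not depend on $N$. For sequences of operators,
$O(1)$ and $o(1)$ refer to the operator norm. The operator $H_N$ is defined as a
form sum in Section \ref{sec:apriori}.

When $\beta>0$, the two transverse components of $\Pi$ do not commute in the
limit, so a Husimi measure on $\R^6$ is not the appropriate object. We use
position, parallel velocity and kinetic energy, which do commute in the limit.
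Set
\[
 \Lambda=(1+D^2)^{1/2},\qquad R=\Lambda^{-2},\qquad
 U=\tfrac12(b\cdot\Pi+\Pi\cdot b).
\]
On the phase space $\Z=\{z=(x,u,\mu)\in\R^3\times\R\times[0,\infty)\}$ set
\[
 e=\tfrac12u^2+\mu|B(x)|,\qquad r=(1+2e)^{-1},\qquad w=ur .
\]
Let $\T$ be the real span of the functions $\varphi(x)w^kr^m$, where $k,m\ge0$
are integers and $\varphi\in\R\oplus C_c^\infty(\R^3)$. Let $\T_0$ be the span of
those with $\varphi\in C_c^\infty$ and $m\ge8$. We quantize linearly by
\[
 \Op(\varphi\,w^kr^m)=\varphi\,(UR)^kR^m .
\]
These gauge covariant operators are $O(1)$ by Lemma \ref{lem:spin}. For an
operator $T$ on $\mathfrak h$ put $X[T]=\frac1N\sum_jT_j$, and put
$X_a=X[\Op(a)]$. We write $\langle f,a\rangle=\int a\,df$.

\begin{definition}[Profile]
Normalized states $\Psi_N\in\mathfrak h_N$ have the \emph{profile} $f$, a
probability measure on $\Z$, if
$\|(X_a-\langle f,a\rangle)\Psi_N\|\to0$ for all $a\in\T$.
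\end{definition}

This law of large numbers plays the role of the factorization of Husimi measures
in \cite{CS}. It implies, for every $k$,
\begin{equation}\label{eq:fact}
 \big\langle\Psi_N,\Op(a_1)_1\cdots\Op(a_k)_k\Psi_N\big\rangle
 \to\langle f,a_1\rangle\cdots\langle f,a_k\rangle .
\end{equation}

\begin{assumptionI}[Classical Initial Data]\label{I1}
$f_0=F_0\,\nu_\beta$ is a probability measure, and $F_0$ is bounded with compact
support.
\end{assumptionI}
\begin{assumptionI}[Initial Many-Body State]\label{I2}
The states $\Psi_{N,0}$ have the profile $f_0$ and satisfy
$\langle\Psi_{N,0},H_N\Psi_{N,0}\rangle\le CN$.
\end{assumptionI}

For a potential $F(x)$ let
\[
 \LL_F=u\,b\cdot\nabla_x-b\cdot\nabla_x\big(\mu|B|+F\big)\,\partial_u .
\]
A \emph{weak solution} of \eqref{eq:dk} is a family of finite positive measures
$g_t$ on $\Z$, with $x$-marginals $\rho_{g_t}$, such that
\begin{equation}\label{eq:weak}
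 \langle g_t,a\rangle-\langle g_0,a\rangle
 =\int_0^t\langle g_s,\LL_{V+W*\rho_{g_s}}a\rangle\,ds,\qquad a\in C_c^\infty(\R^5).
\end{equation}

\begin{proposition}[Well-Posedness of \eqref{eq:dk}]\label{prop:exist}
Let Assumptions \ref{A1}--\ref{A3} and \ref{I1} hold. There is a global weak
solution $f_t=F_t\nu_\beta$ with datum $f_0$, transported by its characteristic
flow. On bounded time intervals its support and its density $\rho_t$ are bounded,
and it is the only weak solution with these two bounds.
\end{proposition}

Our main result is the following.

\begin{theorem}[Convergence to the Drift-Kinetic Equation]\label{thm:main}
Let Assumptions \ref{A1}--\ref{A4}, \ref{I1} and \ref{I2} hold. Then for every
$t\ge0$ the solution $\Psi_{N,t}$ of \eqref{eq:schr} has the profile $f_t$.
\end{theorem}

\begin{corollary}[Densities and Landau Levels]\label{cor}
For every $k$ and $t$, the joint law of $x_1,\dots,x_k$ in the state $\Psi_{N,t}$
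converges weakly to $\rho_t^{\otimes k}$. The limiting distribution of the
magnetic moment does not depend on $t$. In particular, for $0<\beta<\infty$ the
limiting population of each Landau level is conserved.
\end{corollary}

\paragraph{Discussion of the initial data.}
Only the compact support in Assumption \ref{I1} is a restriction. Proposition
\ref{prop:pauli} shows that every profile has a bounded density with respect to
$\nu_\beta$, so the quantization of $\mu$ follows from the Pauli operator itself.

\begin{remark}[Slater Determinants]
Let $\Psi_{N,0}$ be the ground state of $N$ non-interacting electrons in a deep
well $V_0$ and in the field $\lambda B$. For $\beta<\infty$, Assumptions \ref{I1}
and \ref{I2} hold with the Fermi sea $F_0=\one(e+V_0\le E_F)$. For $\beta=\infty$
they hold along a subsequence of every subsequence. See Proposition
\ref{prop:slater}.
\end{remark}

\begin{remark}[Scope]
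The theorem gives no rate. It does not cover point nuclei, zeros of $B$, or the
longer time scale of the transverse drifts. At $\lambda\sim N$ the parameter
$\hbar$ no longer tends to zero. Spin is essential for $\beta=\infty$, where the
Zeeman term cancels the divergent zero-point energy $\frac12\beta_N|B(x)|$.
\end{remark}

\subsection{Proof Strategy}

Write $\dd_FT=\ih[\frac12D^2+F,T]$ and $\dd=\dd_0$. We use the following class of
observables.

\begin{definition}[Tame Observables]
A sequence $T=(T_N)$ of operators on $\mathfrak h$ is \emph{tame} if:
\begin{itemize}
\item[(T1)] $\Lambda^5T=O(1)$ and $T\Lambda^5=O(1)$.
\item[(T2)] There are finitely many sequences $S_\alpha,S'_\alpha=O(1)$ and
indices $j_\alpha$ such that
$\ih[F,T]=\sum_\alpha S_\alpha(\partial_{j_\alpha}F)S'_\alpha$ for all bounded
Lipschitz functions $F$. For each $\alpha$, either $S_\alpha\Lambda^4=O(1)$ or
$\Lambda^4S'_\alpha=O(1)$.
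\end{itemize}
\end{definition}

The \textbf{first step} identifies the one-particle dynamics up to a term that
oscillates with the cyclotron frequency.

\begin{theorem}[Transport Identity]\label{thm:transport}
For $a\in\T_0$ there is a tame $\hat a=\Op(a)+o(1)$ with the following property.
For every real $F\in C_b^\infty$ we have $\dd_F\hat a=O(1)$ and
\begin{equation}\label{eq:transport}
 \dd_F\hat a=\Op(\LL_Fa)+\lambda^{-1}\dd T+o(1)
\end{equation}
for some tame $T$. If $\beta=\infty$, one can take $T=0$.
\end{theorem}

For finite $\beta$ the proof is an operator version of the gyro-averaging by
correctors that is used classically, for example in \cite{FR}. For $\beta=\infty$
this fails, because $\Pi$ is not bounded on states of bounded energy. We then use
the Dirac operator: $-D$ acts as the parallel velocity and commutes exactly with
$D^2$. For this reason no upper bound on $\beta_N$ is needed.

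The \textbf{second step} removes the Coulomb singularity. Fix a radial
$\chi\in C_c^\infty(\{|x|<2\};[0,1])$ with $\chi=1$ on $\{|x|\le1\}$, and put
\[
 W_\ell=W-\kappa\frac{\chi(x/\ell)}{|x|},\qquad \K=X[\Lambda^2],\qquad
 I[F,T]=\frac1{N^2}\sum_{i\ne j}\ih\big[F(x_i-x_j),T_i\big].
\]

\begin{theorem}[Uniform Coulomb Remainder Estimate]\label{thm:coulomb}
Let $T$ be tame and $2\hbar\le\ell\le1$. For all $\Phi,\Phi'\in\mathfrak h_N$ in
the form domain of $\K$,
\[
 \big|\langle\Phi,I[W-W_\ell,T]\Phi'\rangle\big|
 \le C\big(\ell+\hbar^{1/10}\big)\|\K^{1/2}\Phi\|\,\|\K^{1/2}\Phi'\| .
\]
\end{theorem}

The estimate holds for all fermionic states, however correlated. Trace norms of
commutators enter the fermionic mean-field limit in \cite{BPS} and, for Coulomb
forces, in \cite{PRSS,LS}. There they are applied to the solution of an effective
equation. We apply them to the test observable, with the second particle frozen.

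The \textbf{third step} is a compactness argument in the tradition of
\cite{Spohn,CLL,CS}. The limit points solve the infinite hierarchy. As in
\cite{AL}, a superposition principle represents them as mixtures of weak
solutions. These belong to the set $\mathcal M$ of positive measures $g$ on $\Z$
with mass at most one and
\begin{equation}\label{eq:M}
 \langle g,\varphi\,r^2\rangle\le C_0\int\varphi\,dx\qquad
 \text{for all }0\le\varphi\in C_c(\R^3),
\end{equation}
for a fixed constant $C_0$. The last ingredient is uniqueness in this class.

\begin{proposition}[Weak--Strong Uniqueness]\label{prop:unique}
Let $g_t\in\mathcal M$, $0\le t\le t_*$, be a weak solution with $g_0=f_0$ and
$\int_0^{t_*}\langle g_t,r^{-1}\rangle\,dt<\infty$. Then $g_t=f_t$.
\end{proposition}

\subsection{Organization of the Paper}

Sections \ref{sec:transport} and \ref{sec:remainder} prove Theorems
\ref{thm:transport} and \ref{thm:coulomb}. Section \ref{sec:limit} proves Theorem
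\ref{thm:main} and Corollary \ref{cor}. Section \ref{sec:wp} proves Propositions
\ref{prop:exist} and \ref{prop:unique}, and Appendix \ref{app} treats the initial
data.

\section{The Transport Identity in a Strong Magnetic Field}\label{sec:transport}

Recall that $C_c^\infty$ is a core for every power of $D$ \cite{Chernoff}. For
scalar $\varphi$ and vector-valued $c$,
\begin{equation}\label{eq:basic}
\begin{gathered}
 [\Pi_j,\Pi_k]=-i\beta_N\epsilon_{jkl}B_l,\qquad \ih[D,\varphi]=\sigma\cdot\nabla\varphi,\\
 \{D,\sigma\cdot c\}=\Pi\cdot c+c\cdot\Pi+\hbar\,\sigma\cdot(\nabla\times c).
\end{gathered}
\end{equation}
Repeated indices are summed. Since $\dv B=0$, we have
$b\cdot\nabla|B|=-|B|\dv b$. Hence
\begin{equation}\label{eq:Lgen}
\begin{gathered}
 \LL_F\varphi=u\,b\cdot\nabla\varphi,\qquad \LL_Fr=2ur^2\,b\cdot\nabla F,\\
 \LL_Fu=\tfrac12(\dv b)(r^{-1}-1-u^2)-b\cdot\nabla F .
\end{gathered}
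\end{equation}
In particular $\LL_F$ maps $\T_0$ into $\T$ when $F\in C_b^\infty$.

\subsection{Spin and Parallel Velocity}

Let $\Sigma=\sigma\cdot b$ and $P_\pm=\frac12(1\pm\Sigma)$.

\begin{lemma}\label{lem:spin}
For $\psi$ in the domain of $D$,
\[
 \beta_N\|P_+\psi\|^2\le C\|\Lambda\psi\|^2,\qquad
 \|U\psi\|\le\|D\psi\|+C\sqrt\hbar\,\|\Lambda\psi\| .
\]
If $\beta=\infty$, then $UR=-DR+o(1)$.
\end{lemma}

\begin{proof}
The Zeeman term commutes with $P_\pm$. Therefore
\[
 \|DP_+\psi\|^2=\|\Pi P_+\psi\|^2+\beta_N\||B|^{1/2}P_+\psi\|^2,\qquad
 J:=\langle DP_+\psi,DP_-\psi\rangle=\langle P_+\psi,\Pi^2P_-\psi\rangle .
\]
Write $\Pi^2P_-=P_-\Pi^2+2\Pi_j[\Pi_j,P_-]-[\Pi_j,[\Pi_j,P_-]]$. This gives
\[
 |J|\le C\hbar\|DP_+\psi\|\|\psi\|+C\hbar^2\|\psi\|^2 .
\]
Now $\|D\psi\|^2=\|DP_+\psi\|^2+\|DP_-\psi\|^2+2\operatorname{Re}J$ yields
$\|DP_+\psi\|\le C\|\Lambda\psi\|$. The first claim follows, and so does
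$|J|\le C\hbar\|\Lambda\psi\|^2$.

By \eqref{eq:basic},
\[
 U=\tfrac12\{D,\Sigma\}+O(\hbar)=-D+\{D,P_+\}+O(\hbar).
\]
The second claim follows from
$\|D\Sigma\psi\|^2=\|D\psi\|^2-4\operatorname{Re}J$. For the last one let
$\psi=R\phi$ with $\|\phi\|=1$. Then $\|P_+D\psi\|\le C\beta_N^{-1/2}$ and
$\|DP_+\psi\|^2=\langle P_+\psi,D^2\psi\rangle-J\le C(\beta_N^{-1/2}+\hbar)$.
\end{proof}

By linearity it suffices to prove Theorem \ref{thm:transport} for
$a=\varphi w^kr^m$ with $m\ge8$.

\subsection{Bounded Landau Gap}

\begin{proof}[Proof of Theorem \ref{thm:transport} for $\beta<\infty$]
\emph{Words.} A \emph{word} is a product of factors $R$, $\Pi_j$ and matrix
functions that are bounded in $C_b^\infty$ uniformly in $N$. These factors have
the orders $-2$, $1$ and $0$, and orders add. We write $\OO^n$ for a finite sum
of words of order at most $n$.

Let $\|\psi\|_n=\sum_{|\alpha|\le n}\|\Pi^\alpha\psi\|$. Since $\beta_N$ is
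bounded, \eqref{eq:basic} and integration by parts give
\[
 \|\psi\|_1\le C\|\Lambda\psi\|,\qquad
 \|\psi\|_{n+1}\le C\big(\|\Lambda^2\psi\|_{n-1}+\|\psi\|_n\big).
\]
So $\|\psi\|_n$ and $\|\Lambda^n\psi\|$ are uniformly equivalent. With duality,
we obtain $\Lambda^s\OO^n\Lambda^{-s-n}=O(1)$ for every integer $s$.

\emph{A word of order at most $-8$ is tame if all its initial and final segments
have order at most $0$.} Indeed, (T1) is clear. For (T2) use the Leibniz rule
with
\[
 \ih[F,\Pi_j]=-\partial_jF,\qquad \ih[F,R]=R\{D,\sigma\cdot\nabla F\}R .
\]
Each term has the form $S(\partial_jF)S'$. The orders of $S$ and $S'$ are at most
$0$ and add up to at most $-9$, so one of them is at most $-4$. In particular,
\begin{equation}\label{eq:hat1}
 \hat a:=R^4\varphi\,(UR)^kR^{m-4}
\end{equation}
is tame.

\emph{Equations of motion.} We have $\dd R=0$,
$\dd\varphi=\frac12\{\partial_j\varphi,\Pi_j\}$ and
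\begin{equation}\label{eq:eom}
 \dd\Pi_j=\tfrac\lambda2\epsilon_{jlk}\{B_l,\Pi_k\}
 -\tfrac{\beta_N}2\sigma\cdot\partial_jB
 =\lambda(B\times\Pi)_j+\OO^0,\qquad \dd\sigma=\lambda\,B\times\sigma .
\end{equation}
The Lorentz force drops out of $\dd U$ exactly, because
$\epsilon_{jlk}\{b_j,\{B_l,\Pi_k\}\}=2\{\epsilon_{jlk}b_jB_l,\Pi_k\}=0$. For a
symmetric matrix field $M$ put $Q_M=M_{jk}\Pi_j\Pi_k$. With
$M_{jk}=\frac12(\partial_jb_k+\partial_kb_j)$ we find
\begin{equation}\label{eq:dU}
\begin{aligned}
 \dd_F\varphi&=\nabla\varphi\cdot\Pi+\hbar\OO^0,\\
 \dd_FU&=Q_M-\tfrac{\beta_N}2\,\sigma\cdot(b\cdot\nabla)B-b\cdot\nabla F+\hbar\OO^1,\\
 \dd_FR&=2R(\nabla F\cdot\Pi)R+\hbar\OO^{-4}.
\end{aligned}
\end{equation}
This shows $\dd_F\hat a=O(1)$. It also shows
\begin{equation}\label{eq:comm}
 [\varphi,U]=\hbar\OO^0,\qquad[\varphi,R]=\hbar\OO^{-3},\qquad[U,R]=\hbar\OO^{-2}.
\end{equation}
Hence a product of scalar functions and factors $U$, $R$ of total order at most
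$0$ can be reordered at the cost $O(\hbar)$. In particular
$\hat a=\Op(a)+O(\hbar)$.

\emph{Gyro-averaging.} Let $\Omega$ be the matrix of $v\mapsto b\times v$, and
let $M(\theta)=e^{-\theta\Omega}Me^{\theta\Omega}$. Since $b\cdot Mb=0$, the mean
of $M(\theta)$ over $[0,2\pi]$ is $\overline M=\frac12(\dv b)(1-b\otimes b)$.
Call an operator \emph{gyrating} if it is $Q_{M-\overline M}$, or $c\cdot\Pi$ or
$c\cdot\sigma$ with $c\perp b$. Put
\[
 c'=\frac{b\times c}{|B|},\qquad
 M'=\frac1{2\pi|B|}\int_0^{2\pi}\theta\,M(\theta)\,d\theta .
\]
Then $c'\times B=c$ and $|B|\,[M',\Omega]=M-\overline M$. By \eqref{eq:eom}, each
gyrating operator $G$ therefore satisfies
\begin{equation}\label{eq:corr}
 G=\lambda^{-1}\dd G'+\lambda^{-1}\OO^3,
\end{equation}
with $G'=Q_{M'}$, $c'\cdot\Pi$ or $c'\cdot\sigma$, respectively.

We now split \eqref{eq:dU}. Up to gyrating terms and terms of size $\hbar$, an
operator $c\cdot\Pi$ equals $(c\cdot b)U$, and $Q_M$ equals
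$\frac12(\dv b)(\Pi^2-U^2)$. Moreover
$(b\cdot\nabla)B=-(\dv b)B+|B|(b\cdot\nabla)b$, and the last vector is orthogonal
to $b$. So the orbital and spin terms in $\dd_FU$ combine to
\[
 \tfrac12(\dv b)\big(\Pi^2+\beta_N\sigma\cdot B-U^2\big)=\tfrac12(\dv b)(R^{-1}-1-U^2).
\]
Thus the non-gyrating parts of \eqref{eq:dU} are the expressions \eqref{eq:Lgen},
with $U,R$ in place of $u,r$. By the Leibniz rule and \eqref{eq:comm}, they
contribute $\Op(\LL_Fa)+O(\hbar)$ to $\dd_F\hat a$.

Every other term has the form $SGS'$, where $G$ is gyrating and $S,S'$ are
products of $\varphi$, $U$ and $R$. Put $T=SG'S'$. The words in $T$ have order at
most $-15$ and satisfy the segment condition, so $T$ is tame. By \eqref{eq:dU}
and \eqref{eq:corr}, $SGS'=\lambda^{-1}\dd T+O(\lambda^{-1})$. Summing these
terms gives \eqref{eq:transport}.
\end{proof}

\subsection{Diverging Landau Gap}

\begin{proof}[Proof of Theorem \ref{thm:transport} for $\beta=\infty$]
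Let $G_\pm=(D\pm i)^{-1}$. Then $R=G_+G_-$, $DR=\frac12(G_++G_-)$, and
\begin{equation}\label{eq:res}
 \ih[F,G_\pm]=G_\pm(\sigma\cdot\nabla F)G_\pm .
\end{equation}
So scalar functions commute with $G_\pm$ up to $O(\hbar)$. Define
\begin{equation}\label{eq:hat2}
 \hat a:=R^4\varphi\,q(D),\qquad q(D)=(-DR)^kR^{m-4}.
\end{equation}
By Lemma \ref{lem:spin}, $\hat a=\Op(a)+o(1)$. More generally, up to $o(1)$, the
operator $\Op(c)$ is obtained from $c\in\T$ by substituting $\mu=0$ and $u=-D$.

Property (T1) is clear. Both $R^4$ and $q(D)$ are linear combinations of products
of at least eight resolvents. Apply \eqref{eq:res} to one resolvent of such a
product. At least four resolvents are then adjacent to $\sigma\cdot\nabla F$ on
one side. Absorbing $\sigma_j$ into the other side gives (T2).

We have $P_-(\sigma\cdot c)P_-=-(b\cdot c)P_-$, and
$\|P_+\Lambda^{-1}\|\le C\beta_N^{-1/2}$ by Lemma \ref{lem:spin}. Hence, for
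bounded $c$,
\[
 \Lambda^{-1}(\sigma\cdot c+b\cdot c)\Lambda^{-1}=O(\beta_N^{-1/2}).
\]
In $\dd\hat a=\frac12R^4\{D,\sigma\cdot\nabla\varphi\}q(D)$ and in the expansion
of $\ih[F,\hat a]$ by \eqref{eq:res}, every factor $\sigma$ has a resolvent to
spare on each side. So $\dd_F\hat a=O(1)$, and we may replace $\sigma$ by $-b$ at
the cost $o(1)$. Let $p(D)=R^4q(D)$. Since the derivative of $G_\pm$ with respect
to $D$ is $-G_\pm^2$, we obtain
\[
 \dd_F\hat a=-(b\cdot\nabla\varphi)\,D\,p(D)+(b\cdot\nabla F)\,\varphi\,p'(D)+o(1).
\]
On $\{\mu=0\}$ we have $a=\varphi(x)p(-u)$. Hence the right side equals
$\Op(\LL_Fa)+o(1)$.
\end{proof}

\subsection{The Limiting Phase Space}

We have $r-r^2-w^2=2\mu|B|r^2$. So $z\mapsto(x,w,r)$ identifies $\Z$ with the
subset $\{x\ne\infty,\ r>0\}$ of the compact space
\[
 \overline\Z=(\R^3\cup\{\infty\})\times\{(w,r):w^2\le r-r^2\}.
\]
By the Stone--Weierstrass theorem, $\T$ is dense in $C(\overline\Z;\R)$ and
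$\T_0$ is dense in $C_0(\Z;\R)$. Let $\mathfrak Q$ be the $C^*$-algebra of
bounded sequences of operators on $\mathfrak h$ modulo the sequences that are
$o(1)$.

\begin{lemma}\label{lem:symbol}
The map $\Op$ extends to a unital $*$-homomorphism
$\pi:C(\overline\Z)\to\mathfrak Q$. In particular
$\limsup\|\Op(a)\|\le\|a\|_\infty$. If $\beta=\infty$, then $\pi(a)$ depends only
on the restriction of $a$ to $\{w^2=r-r^2\}$.
\end{lemma}

\begin{proof}
The classes of $\varphi$, $UR$ and $R$ are self-adjoint and commute. This follows
from \eqref{eq:comm} if $\beta<\infty$, and from \eqref{eq:res} and Lemma
\ref{lem:spin} if $\beta=\infty$. Since $(DR)^2=R-R^2$, Lemma \ref{lem:spin}
gives $(UR)^2\le R-R^2$ in $\mathfrak Q$, with equality if $\beta=\infty$. Now
apply the joint functional calculus.
\end{proof}

\section{Bounding the Coulomb Remainder}\label{sec:remainder}

We use the Lieb--Thirring inequality of Erd\H os and Solovej \cite{ES04}, which
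is linear in the field strength. The length scales on which $sB$ varies do not
depend on $s$, so under Assumption \ref{A1} it reads as follows. There is
$C=C(B)$ such that for all $s\ge1$ and $F\ge0$,
\[
 \Tr\big([\sigma\cdot(-i\nabla+sA)]^2-F\big)_-\le C\int\big(F^{5/2}+sF^{3/2}+sF\big)\,dx .
\]
Taking $s=\lambda/\hbar$ and using \eqref{eq:scaling}, we get
\begin{equation}\label{eq:LT}
 \Tr(D^2-F)_-\le CN\int\big(F^{5/2}+F\big)\,dx .
\end{equation}
On antisymmetric functions of any number of variables, the exclusion principle
gives
\begin{equation}\label{eq:pauli}
 \Big\|\sum_iS_i\Big\|\le\|S\|_{\Sch^1},\qquad
 \sum_iF(x_i)\le\sum_iD_i^2+\Tr(D^2-F)_- ,
\end{equation}
where $\Sch^p$ denotes the Schatten classes. Tile $\R^3$ by cubes $Q$ of side
$\hbar$, and set $[F]_\hbar=\hbar^3\sum_Q\sup_Q|F|$.

\begin{lemma}[Local Trace Bound]\label{lem:trace}
$\|F\Lambda^{-4}\|_{\Sch^1}\le CN[F]_\hbar$.
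\end{lemma}

\begin{proof}
Let $Q$ be any cube of side comparable to $\hbar$, and let $e_1\le e_2\le\cdots$
be the eigenvalues of the form $\|D\psi\|^2$ on $H_0^1(2Q)$. Apply \eqref{eq:LT}
with $F=2L\one_{2Q}$ and $L\ge1$. It shows that at most $CN\hbar^3L^{3/2}$ of
them are below $L$. Hence $\sum_n(1+e_n)^{-2}\le CN\hbar^3$.

Choose $\theta\in C_c^\infty(2Q)$ with $\theta=1$ on $Q$ and
$|\theta|+\hbar|\nabla\theta|\le C$, and let $G=(D+i)^{-1}$. The operator
$\theta G$ is uniformly bounded from $L^2$ into $H_0^1(2Q)$ with the graph norm
of $D$. Therefore $\|\one_QG\|_{\Sch^4}^4\le CN\hbar^3$.

Next, $\theta G=G\theta+G[D,\theta]G$ gives
\[
 \one_QG^n=\one_QG\,\big(\theta G^{n-1}+[D,\theta]G^n\big).
\]
The functions $\theta$ and $[D,\theta]$ are bounded and supported in $2Q$.
H\"older's inequality yields, for $n=2,3,4$,
\[
 \|\one_QG^n\|_{\Sch^{4/n}}\le C\|\one_QG\|_{\Sch^4}\|\one_{2Q}G^{n-1}\|_{\Sch^{4/(n-1)}} .
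\]
So $\|\one_Q\Lambda^{-4}\|_{\Sch^1}=\|\one_QG^4\|_{\Sch^1}\le CN\hbar^3$. Summing
over the tiling proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coulomb}]
Split $W-W_\ell=W^{\rm mid}+W^{\rm core}$, where
$W^{\rm core}=\kappa\chi(x/\hbar)/|x|$. In the sums over $i\ne j$ we fix $j$ and
the coordinates of the $j$-th particle, and call its position $y$. The wave
functions remain antisymmetric in the other particles, so \eqref{eq:pauli}
applies to the sum over $i$.

\emph{The intermediate part.} We have
$|\nabla W^{\rm mid}|\le C(|x|+\hbar)^{-2}\one_{|x|\le2\ell}$, and hence
$[\nabla W^{\rm mid}(\cdot-y)]_\hbar\le C\ell$. By (T2) and Lemma
\ref{lem:trace},
\[
 \sup_y\big\|\ih[W^{\rm mid}(\cdot-y),T]\big\|_{\Sch^1}\le CN\ell .
\]
So \eqref{eq:pauli} gives $\|I[W^{\rm mid},T]\|\le C\ell$ on $\mathfrak h_N$.

\emph{The core.} Let $v=|W^{\rm core}|$ and $v_{ij}=v(x_i-x_j)$. Then
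$\int v^{5/2}\le C\hbar^{1/2}$ and $\int v\le C\hbar^2$. Applying \eqref{eq:LT}
and \eqref{eq:pauli} with $F=\hbar^{-1/5}v(\cdot-y)$ gives
\begin{equation}\label{eq:core1}
 \frac1{N^2}\sum_{i\ne j}v_{ij}\le C\hbar^{1/5}\K .
\end{equation}
Now choose a cutoff $\theta$ at scale $\hbar$ that equals one on the support of
$v(\cdot-y)$. Put $\gamma=\theta TT^*\theta$, so that $0\le\gamma\le C$. By (T1)
and Lemma \ref{lem:trace}, $\Tr D\gamma D=\|D\theta T\|_{\Sch^2}^2\le CN\hbar^3$.
With $F=\hbar v(\cdot-y)$, inequality \eqref{eq:LT} gives
\[
 \hbar\Tr\big(T^*v(\cdot-y)T\big)=\Tr F\gamma
 \le\Tr D\gamma D+C\Tr(D^2-F)_-\le CN\hbar^3 .
\]
By \eqref{eq:pauli} it follows that
\begin{equation}\label{eq:core2}
 \frac1{N^2}\sum_{i\ne j}T_i^*v_{ij}T_i\le C\hbar^2 .
\end{equation}
The same holds with $T^*$ in place of $T$. We estimate the two terms of the
commutator separately by the Cauchy--Schwarz inequality. By \eqref{eq:core1} and
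\eqref{eq:core2}, each is at most
$C\hbar^{-1}\cdot\hbar^{1/10}\cdot\hbar\,\|\K^{1/2}\Phi\|\|\K^{1/2}\Phi'\|$.
\end{proof}

\section{Convergence to the Drift-Kinetic Equation}\label{sec:limit}

Fix $t_*>0$. We consider $t\in[0,t_*]$ and write
$\langle\,\cdot\,\rangle_t$ for the expectation in $\Psi_{N,t}$.

\subsection{A Priori Bounds}\label{sec:apriori}

Apply \eqref{eq:LT} and \eqref{eq:pauli} with one particle frozen, as in
\cite{LL}, and with $F=2|\kappa||x-y|^{-1}\one_{|x-y|<1}$. This gives
\[
 \frac1N\sum_{i<j}|W(x_i-x_j)|\le\frac14\sum_jD_j^2+CN .
\]
So $H_N$ is a self-adjoint form sum with the form domain of $\K$. Conservation of
energy yields
\begin{equation}\label{eq:energy}
 \sup_t\,\langle\K\rangle_t\le C .
\end{equation}
Let $\theta_L=1-\chi(\cdot/L)$. Since
$\dd\theta_L=\frac12\{D,\sigma\cdot\nabla\theta_L\}$, the time derivative of
$\langle X[\theta_L]\rangle_t$ is at most $C/L$. As $f_0$ has compact support, we
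get for large $L$
\begin{equation}\label{eq:tight}
 \limsup_{N\to\infty}\ \sup_{t\le t_*}\,\langle X[\theta_L]\rangle_t\le C/L .
\end{equation}

Let $T$ be tame. By (T1), $X[T]$ and its adjoint are uniformly bounded on the
form domain of $\K$, with the norm $\|\K^{1/2}\cdot\|$. As forms on this domain,
\begin{equation}\label{eq:heis}
 \ih[H_N,X[T]]=X[\dd_VT]+I[W,T].
\end{equation}
By (T2), for bounded Lipschitz $F$,
\begin{equation}\label{eq:lip}
 \big\|\ih[F,T]\big\|+\|I[F,T]\|\le C\|\nabla F\|_\infty .
\end{equation}
Together with Theorem \ref{thm:coulomb} for $\ell=1$, this shows that all terms
of \eqref{eq:heis} other than $X[\dd T]$ are uniformly bounded forms. For
$T=\hat a$ the term $X[\dd\hat a]$ is bounded as well. Hence, for
$a_1,\dots,a_n\in\T_0$,
\begin{equation}\label{eq:equi}
 \Big|\frac{d}{dt}\big\langle X[\hat a_1]\cdots X[\hat a_n]\big\rangle_t\Big|\le C .
\end{equation}
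Finally, $\|[X[S],X[S']]\|\le2\|S\|\|S'\|/N$. So the order of uniformly bounded
factors $X[S]$ does not matter in the limit.

\subsection{Weak Compactness}

\begin{proposition}\label{prop:compact}
Every subsequence has a further subsequence, and a weakly continuous family of
probability measures $\PP_t$ on $\mathcal M$, such that for all $t\in[0,t_*]$ and
$a_1,\dots,a_n\in\T$,
\begin{equation}\label{eq:definetti}
 \lim\big\langle X_{a_1}\cdots X_{a_n}\big\rangle_t
 =\int\prod_{l=1}^n\langle g,a_l\rangle\,\PP_t(dg).
\end{equation}
Moreover $\PP_0=\delta_{f_0}$, $\PP_t$-almost every $g$ has mass one, and
$\int\langle g,r^{-1}\rangle\,\PP_t(dg)\le C$. The set $\mathcal M$ carries the
vague topology, in which it is compact.
\end{proposition}

\begin{proof}
Fix $t$ first. Up to $O(1/N)$, the left side of \eqref{eq:definetti} is the
expectation of $\Op(a_1)_1\cdots\Op(a_n)_n$. By Lemma \ref{lem:symbol}, applied
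in each of the $n$ variables, these expectations converge along a subsequence to
the integrals against a probability measure on $\overline\Z^{\,n}$. These
measures are symmetric and consistent in $n$. By the Hewitt--Savage theorem
\cite{HS} they are the moments $\int g^{\otimes n}\PP_t(dg)$ of a probability
measure $\PP_t$ on the probability measures on $\overline\Z$.

Test \eqref{eq:energy} with $\min(L,r^{-1})$ and let $L\to\infty$. This gives
$\int\langle g,r^{-1}\rangle\,\PP_t(dg)\le C$. Together with \eqref{eq:tight}, it
shows that $g(\Z)=1$ almost surely. By Lemma \ref{lem:trace} and
\eqref{eq:pauli}, for $\varphi\in C_c^\infty$,
\[
 \limsup\|X_{\varphi r^2}\|\le C_0\|\varphi\|_{L^1}.
\]
So all moments of $\langle g,\varphi r^2\rangle$ are bounded by the corresponding
powers of $C_0\|\varphi\|_{L^1}$. Using a countable dense set of $\varphi$, we
conclude that $g\in\mathcal M$ almost surely.

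In particular $\PP_t$ is determined by its moments for $a_l$ in a countable dense
subset of $\T_0$. By \eqref{eq:equi} and the Arzel\`a--Ascoli theorem, these
moments converge along one subsequence for all $t$, and their limits are
continuous in $t$. Assumption \ref{I2} gives $\PP_0=\delta_{f_0}$.
\end{proof}

\subsection{Convergence to the Infinite Hierarchy}

We work along the subsequence of Proposition \ref{prop:compact}. First we show
that the oscillating term of \eqref{eq:transport} averages out.

\begin{lemma}[Averaging]\label{lem:avg}
Let $T$ be tame with $\lambda^{-1}\dd T=O(1)$. Let each of $a_1,\dots,a_n$ belong
to $\T_0$ or be a function $\theta\in C_c^\infty(\R^3)$. Then
\[
 \int_0^t\big\langle X[\lambda^{-1}\dd T]\,X_{a_1}\cdots X_{a_n}\big\rangle_s\,ds\to0 .
\]
\end{lemma}

\begin{proof}
Suppose that all $a_l$ lie in $\T_0$. By Section \ref{sec:apriori},
\[
 \lambda^{-1}\frac d{ds}\big\langle X[T]X[\hat a_1]\cdots X[\hat a_n]\big\rangle_s
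 =\big\langle X[\lambda^{-1}\dd T]X[\hat a_1]\cdots X[\hat a_n]\big\rangle_s+O(\lambda^{-1}).
\]
The integral of the left side is $O(\lambda^{-1})$, which proves the claim.

A factor $\theta(x)$ is approximated by
$\theta_p=\theta\,(1-(1-r)^p)^8\in\T_0$. By \eqref{eq:definetti},
$\|X_{\theta-\theta_p}\Psi_{N,s}\|^2$ converges to
$\int\langle g,\theta-\theta_p\rangle^2\,\PP_s(dg)$. This tends to zero boundedly
as $p\to\infty$.
\end{proof}

\begin{proposition}[The Infinite Hierarchy]\label{prop:hier}
Let $a_1,\dots,a_n\in C_c^\infty(\R^5)$, $\phi\in C^1(\R^n)$ and
$\mathbf a(g)=(\langle g,a_l\rangle)_{l\le n}$. Then
\begin{equation}\label{eq:hier}
 \int\phi(\mathbf a(g))\,(\PP_t-\PP_0)(dg)
 =\int_0^t\!\!\int\sum_{l=1}^n\partial_l\phi(\mathbf a(g))\,
 \langle g,\LL_{V+W*\rho_g}a_l\rangle\,\PP_s(dg)\,ds .
\end{equation}
\end{proposition}

\begin{proof}
First let $a_l\in\T_0$ and $\phi(y)=y_1\cdots y_n$. Differentiate
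$\langle X[\hat a_1]\cdots X[\hat a_n]\rangle_s$ by \eqref{eq:heis} and integrate
in time. Consider the term in which the commutator falls on $\hat a=\hat a_l$. We
make three approximations, on the quantum side and in \eqref{eq:hier}
simultaneously.

\emph{(i) The singularity.} Replace $W$ by $W_\ell$. On the quantum side the
error is $C(\ell+\hbar^{1/10})$, by Theorem \ref{thm:coulomb} and
\eqref{eq:energy}. On the classical side it is $C\ell$, by \eqref{eq:M} and the
bounds $|\partial_ua|\le Cr^2$ and $\|\nabla(W-W_\ell)\|_{L^1}\le C\ell$.

\emph{(ii) Smoothing.} Replace $V$ and $W_\ell$ by mollifications $\tilde V$ and
$\tilde W$ in $C_b^\infty$ whose gradients are uniformly close to the original
ones. The error is controlled by \eqref{eq:lip}.

\emph{(iii) Separation of variables.} Write $1-\theta_L=\sum_\alpha\theta_\alpha$
as a finite sum, where $0\le\theta_\alpha\in C_c^\infty$ is supported within
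distance $\varepsilon$ of a point $y_\alpha$. Replace $\tilde W(x-y)$ by
$\sum_\alpha F_\alpha(x)\theta_\alpha(y)$, with
$F_\alpha=\tilde W(\cdot-y_\alpha)$. The $x$-gradient of the difference is at
most $C(\varepsilon+\theta_L(y))$. Use (T2) for each fixed $y$, and then
\eqref{eq:tight}. In the limit $N\to\infty$ the error tends to zero as
$\varepsilon\to0$ and $L\to\infty$, for fixed $\tilde W$.

After these steps, the commutator \eqref{eq:heis} has become
\[
 X[\dd_{\tilde V}\hat a]+\sum_\alpha X\big[\ih[F_\alpha,\hat a]\big]\,X[\theta_\alpha]+O(1/N).
\]
Apply Theorem \ref{thm:transport} with $F=\tilde V$, $F=F_\alpha$ and $F=0$. By
Lemma \ref{lem:avg}, under the time integral we may replace this operator by
\[
 X_{\LL_{\tilde V}a}-\sum_\alpha X_{(b\cdot\nabla F_\alpha)\partial_ua}\,X_{\theta_\alpha}.
\]
The limit $N\to\infty$ now follows from \eqref{eq:definetti} and dominated
convergence. Removing the approximations in the order (iii), (ii), (i) gives
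\eqref{eq:hier}.

By linearity \eqref{eq:hier} holds for polynomials $\phi$, and by approximation
for $\phi\in C^1$. Finally let $a\in C_c^\infty(\R^5)$. On $\Z$, the function
$a/r^8$ is smooth in $(x,w,r)$ and vanishes near $r=0$. Approximate it in $C^1$
by polynomials in $(x,w,r)$ times a fixed cutoff in $x$. This gives
$a^{(p)}\in\T_0$ such that $a-a^{(p)}$, $\LL_0(a-a^{(p)})$ and
$\partial_u(a-a^{(p)})$ are bounded by $o(1)\,r^7$ as $p\to\infty$. By
\eqref{eq:M}, both sides of \eqref{eq:hier} converge.
\end{proof}

\subsection{Identification of the Solution}

We use the superposition principle in $\R^\infty$ of Ambrosio and Trevisan
\cite[Thm.~7.1]{AT}. It concerns a weakly continuous family of probability
measures on $\R^\infty$ that solves the continuity equation, tested with smooth
cylindrical functions, for a Borel vector field with integrable components. It
states that the family consists of the time marginals of a probability measure on
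the integral curves of that field.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a sequence $(a_l)$ that is dense in $C_c^\infty(\R^5)$. The map
$g\mapsto(\langle g,a_l\rangle)_l$ embeds $\mathcal M$ as a compact subset of
$\R^\infty$. On this subset define a vector field with components
$\langle g,\LL_{V+W*\rho_g}a_l\rangle$, and extend it by zero. Each component is
Borel, and it is bounded by \eqref{eq:M}.

By Proposition \ref{prop:hier} and the superposition principle, $\PP_t$ is the
law of $g_t$ for a random integral curve. Almost surely the curve lies in
$\mathcal M$ at all rational times, and hence at all times. It satisfies
\eqref{eq:weak} and $g_0=f_0$. By Proposition \ref{prop:compact} and Fubini's
theorem, it also satisfies $\int_0^{t_*}\langle g_t,r^{-1}\rangle\,dt<\infty$.
Proposition \ref{prop:unique} gives $g_t=f_t$, so $\PP_t=\delta_{f_t}$.

Since $X_a^*=X_a+o(1)$, formula \eqref{eq:definetti} with $n=1,2$ yields
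$\|(X_a-\langle f_t,a\rangle)\Psi_{N,t}\|\to0$. The limit does not depend on the
subsequence, and $t_*$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply \eqref{eq:fact} to functions of $x$ alone. The limit is a probability
measure, so the convergence is weak. The remaining statements hold because $\mu$
is constant along characteristics.
\end{proof}

\section{Well-Posedness of the Drift-Kinetic Equation}\label{sec:wp}

The arguments of this section adapt those of Dobrushin \cite{Dob} and Loeper
\cite{Loeper}. Let $\omega(s)=s(1-\log s)$ on $[0,1]$; this function is
increasing and concave. For every bounded set $\mathcal B\subset\R^3$,
\begin{equation}\label{eq:loglip}
 \int_{\mathcal B}|\nabla W(x-y)-\nabla W(x-y')|\,dx
 \le C_{\mathcal B}\,\omega\big(1\wedge|y-y'|\big).
\end{equation}
To see this for small $|y-y'|$, split the integral at $|x-y|=2|y-y'|$. Use
$|\nabla W|\le C(1+|x|^{-2})$ inside and $|\nabla^2W|\le C(1+|x|^{-3})$ outside.
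We write $E_g=\nabla W*\rho_g$.

\begin{proof}[Proof of Proposition \ref{prop:exist}]
For a mollified $W$, the usual fixed point argument \cite{Dob} gives a global
solution. Its flow preserves $\mu$. It also preserves $\nu_\beta$, because
$\dv(|B|b)=0$.

Let $P(t)$ be one plus the largest value of $|u|$ on the support. Since $\mu$
stays bounded, $\|\rho_t\|_\infty\le CP(t)$. The field is bounded by
$C(1+\|\rho_t\|_\infty^{2/3})$. Hence
$P(t)\le P(0)+C\int_0^tP(s)^{2/3}\,ds$. So the support and the density are
bounded on bounded time intervals, uniformly in the mollification.

By \eqref{eq:loglip} the fields are uniformly log-Lipschitz, so the flows are
equicontinuous. Along a subsequence they converge to a flow $Z_t$. The fields
converge as well, because the densities are uniformly bounded. Then
$f_t=(Z_t)_\#f_0$ is the required solution.

Any weak solution with bounded support and bounded density has mass one and
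satisfies the hypotheses of Proposition \ref{prop:unique} for some $C_0$. This
gives uniqueness.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unique}]
\emph{Representation by characteristics.} Let
$\mathcal E=\langle g_t,r^{-1}\rangle$. Let $\rho$ and $\rho'$ be the
$x$-marginals of $g_t$ and $r^{1/2}g_t$. Apply H\"older's inequality at fixed $x$
and use \eqref{eq:M}. This gives $\int\rho^{3/2}+\int(\rho')^2\le C\mathcal E$.
Interpolating with the mass, we get $\|\rho\|_{4/3}\le C\mathcal E^{1/2}$. Since
$|x|^{-2}\one_{|x|<1}\in L^{4/3}$, Young's inequality yields
\[
 \int r^{1/2}|E_{g_t}|\,dg_t\le C+C\|\rho'\|_2\|\rho\|_{4/3}\le C(1+\mathcal E).
\]
Equation \eqref{eq:weak} is a continuity equation on $\R^5$ with the vector field
\[
 \mathbf v_t=\big(ub,\ -b\cdot(\mu\nabla|B|+\nabla V+E_{g_t}),\ 0\big).
\]
On $\Z$ we have $|\mathbf v_t|/(1+|z|)\le C(1+r^{1/2}|E_{g_t}|)$. Hence
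$\int_0^{t_*}\!\int|\mathbf v_t|(1+|z|)^{-1}\,dg_t\,dt<\infty$. Under this
condition, Ambrosio's superposition principle \cite[Thm.~3.4]{AC} provides a
probability measure $\eta$ on the integral curves $\gamma$ of $\mathbf v$ such
that $\gamma_t$ has law $g_t$.

\emph{Comparison.} Let $Z_t$ be the flow of $f_t$, and put
\[
 \Delta_t=1\wedge|\gamma_t-Z_t(\gamma_0)|,\qquad d(t)=\int\Delta_t\,d\eta .
\]
Only the times with $\Delta_t<1$ contribute to the growth of $\Delta_t$. At these
times $\gamma_t$ lies in a fixed compact set $K\subset\Z$. On $K$ the vector
field of $f$ is log-Lipschitz. Writing $x_t$ for the position component of
$\gamma_t$, we obtain
\[
 \dot\Delta_t\le C\omega(\Delta_t)+\one_K(\gamma_t)\,|E_{g_t}-E_{f_t}|(x_t).
\]
By \eqref{eq:M}, the $x$-marginal of $\one_Kg_t$ is bounded and supported in a
ball $\mathcal B$. The $\eta$-integral of the last term is therefore at most
\[
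 C\int_{\mathcal B}|E_{g_t}-E_{f_t}|\,dx\le C\int\omega(\Delta_t)\,d\eta .
\]
Here we used \eqref{eq:loglip} and the coupling $(\gamma_t,Z_t(\gamma_0))$ of
$g_t$ and $f_t$. Jensen's inequality gives
$d(t)\le C\int_0^t\omega(d(s))\,ds$, and Osgood's lemma gives $d=0$.
\end{proof}

\appendix

\section{Slater Determinants as Initial Data}\label{app}

Throughout this appendix, Assumptions \ref{A1} and \ref{A4} hold. By
\eqref{eq:hat1}, \eqref{eq:hat2} and Lemma \ref{lem:trace},
\begin{equation}\label{eq:hattrace}
 \|\hat a\|_{\Sch^1}\le C_{k,m}\,N[\varphi]_\hbar\qquad\text{for }a=\varphi w^kr^m\in\T_0 .
\end{equation}
So an error $o(1)$ that multiplies $\hat a$ contributes $o(N)$ to a trace.

\begin{lemma}[Density of States]\label{lem:weyl}
Every subsequence has a further subsequence, and a positive Radon measure $\tau$
on $\Z$, such that
\begin{equation}\label{eq:tau}
 \lim N^{-1}\Tr\big(\hat a^*\Op(c)\,\hat a\big)=\int c\,a^2\,d\tau,\qquad a\in\T_0,\ c\in\T .
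\end{equation}
If $\beta<\infty$, then $\tau=\nu_\beta$. If $\beta=\infty$, then
$\tau=\vartheta(x)\,dx\,du\,\delta_0(d\mu)$ with $\vartheta\le C$, and
$\int_{\mathcal B}\vartheta\ge c_{\mathcal B}>0$ for every ball $\mathcal B$. The
constants do not depend on the subsequence.
\end{lemma}

\begin{proof}
By \eqref{eq:hattrace} and Lemma \ref{lem:symbol}, along a subsequence
$N^{-1}\Tr(\Op(c)\hat a)\to\int c\,d\tau_a$ with measures $\tau_a$ on
$\overline\Z$. Cyclicity of the trace gives $a'\tau_a=a\tau_{a'}$. Hence
$\tau_a=a\tau$ on $\Z$ for a single measure $\tau$, and \eqref{eq:tau} follows.
Taking $c$ to be a square shows that $\tau\ge0$.

\emph{The case $\beta<\infty$.} Let $Y=\Op(c)\hat a$ with $c,a\in\T_0$. Take a
real $\theta\in C_c^\infty$ with $\int\theta^2=1$, and put
$\theta_q=\theta((\cdot-q)/\hbar)$. Then
\[
 N^{-1}\Tr Y=(1+\beta_N)^{-1}\int\Tr(\theta_qY\theta_q)\,dq ,
\]
and the integrand vanishes for $q$ outside a bounded set.

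Put $x=q+\hbar y$ and use the Poincar\'e gauge centred at $q$. The coefficients
of $\Pi$ then converge locally in $C^\infty$ to those of
$-i\nabla_y+\frac\beta2B(q)\times y$. So $R$, $UR$ and $Y$ converge strongly to
their counterparts for this constant field. By the mapping property of words,
$(1-\Delta_y)\theta Y\theta(1-\Delta_y)$ is bounded uniformly in $N$ and $q$.
Since $(1-\Delta_y)^{-1}$ is locally Hilbert--Schmidt, the traces are bounded and
converge.

For the constant field, $\frac12D^2=\frac12u^2+n\beta|B(q)|$. The density of
states is $\beta|B(q)|\,du/4\pi^2$ for $n=0$, and twice this for $n\ge1$. For
$\beta=0$ it is $2(2\pi)^{-3}d^3p=2|B(q)|\,du\,d\mu/4\pi^2$. Hence
$\tau=\nu_\beta$.

\emph{The case $\beta=\infty$, upper bound.} By Lemma \ref{lem:symbol}, $\tau$ is
carried by $\{\mu=0\}$. For $F\in C_b^\infty$ and $a,a'\in\T_0$ we have
$\Tr[F,\hat a\hat a']=0$. Theorem \ref{thm:transport} with $T=0$ turns this into
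\[
 \int(b\cdot\nabla F)\,\partial_u(aa')\,d\tau=0 .
\]
As in the proof of Proposition \ref{prop:hier}, $aa'$ can be replaced by any test
function. Near any point we can choose $F$ with $b\cdot\nabla F>0$. Therefore
$\partial_u\tau=0$. By \eqref{eq:hattrace},
$\int\varphi r^8\,d\tau\le C\int\varphi$ for $\varphi\ge0$. This gives the stated
form of $\tau$ with $\vartheta\le C$.

\emph{The case $\beta=\infty$, lower bound.} By Darboux's theorem there are
coordinates $(\xi_1,\xi_2,s)$ on a small cube inside $\mathcal B$, centred at the
origin, with $B=\nabla\xi_1\times\nabla\xi_2$. After a gauge transformation
$A=\xi_1\nabla\xi_2$ there. Let $\zeta_\pm$ be smooth unit spinors with
$\Sigma\zeta_\pm=\pm\zeta_\pm$. Since $\nabla\xi_n\perp b$, we have
$(\sigma\cdot\nabla\xi_n)\zeta_-=c_n\zeta_+$ for $n=1,2$, and
$\bar c_1c_2=\nabla\xi_1\cdot\nabla\xi_2-i|B|$. So $\alpha=ic_2/c_1$ has positive
real part.

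Let $\chi_0$ be a cutoff in the cube that equals one near the origin. For
integers $|j|\le\varepsilon\lambda/\hbar$ and $|k|\le1/\hbar$, with a small fixed
$\varepsilon$, put $\eta_j=j\hbar/\lambda$ and
\[
 \psi_{jk}=(\lambda/\hbar)^{1/4}\chi_0\,e^{i(ks-j\xi_2)}
 \exp\Big(-\frac\lambda{2\hbar}\,\alpha(\eta_j,\xi_2,s)(\xi_1-\eta_j)^2\Big)\zeta_- .
\]
Then $\|\psi_{jk}\|\ge1/C$. In $D\psi_{jk}$, the only terms that are not
obviously bounded carry the factor
$\lambda(\xi_1-\eta_j)\big(ic_1\alpha(\eta_j,\xi_2,s)+c_2\big)$. The bracket
vanishes at $\xi_1=\eta_j$, so these terms have norm $O(\hbar)$. Thus
$\|D\psi_{jk}\|\le C$, and Jensen's inequality gives $\|R^8\psi_{jk}\|\ge1/C$.

Integrating by parts twice in $\xi_2$ and twice in $s$ gives
\[
 |\langle\psi_{jk},\psi_{j'k'}\rangle|\le C(1+|j-j'|)^{-2}(1+|k-k'|)^{-2}.
\]
By the Schur test, $\sum_{j,k}|\psi_{jk}\rangle\langle\psi_{jk}|\le C$. Take
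$\varphi\in C_c^\infty(\mathcal B;[0,1])$ equal to one on the support of
$\chi_0$. There are at least $N/C$ pairs $(j,k)$, so
\[
 \int\varphi^2r^{16}\,d\tau=\lim N^{-1}\|R^8\varphi\|_{\Sch^2}^2
 \ge\liminf\frac1{CN}\sum_{j,k}\|R^8\psi_{jk}\|^2\ge\frac1C .\qedhere
\]
\end{proof}

\begin{proposition}[Pauli Bound for Profiles]\label{prop:pauli}
Every profile $f$ satisfies $f\le\tau$. Hence $f=F\nu_\beta$, with $F\le1$ if
$\beta<\infty$ and $F\le C$ if $\beta=\infty$.
\end{proposition}

\begin{proof}
Apply the first inequality of \eqref{eq:pauli} to the positive operator
$\hat a^*\Op(c)^*\Op(c)\hat a$. With \eqref{eq:tau} it gives
$\int c^2a^2\,df\le\int c^2a^2\,d\tau$ for all $c\in\T$ and $a\in\T_0$.
\end{proof}

\begin{proposition}[Trapped Ground States]\label{prop:slater}
Let $V_0$ be smooth, with $0\le V_0\le V_\infty$, $V_0=0$ on a ball $\mathcal B$,
and $V_0=V_\infty$ outside a bounded set. Suppose that $V_\infty$ is large
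enough, depending on $B$, $\mathcal B$ and $\beta$. Then for large $N$ the
operator $h=\frac12D^2+V_0$ has at least $N$ eigenvalues below $V_\infty$.

Let $\Psi_{N,0}$ be the Slater determinant of $N$ lowest eigenfunctions. Along
any subsequence as in Lemma \ref{lem:weyl}, Assumptions \ref{I1} and \ref{I2}
hold with
\[
 f_0=\one(e+V_0\le E_F)\,\tau,\qquad\text{where }\ \tau(\{e+V_0\le E_F\})=1 .
\]
If $\beta<\infty$, they hold along the whole sequence, with $\tau=\nu_\beta$.
\end{proposition}

\begin{proof}
The measure $\tau$ is Lebesgue measure in $u$. So
$E\mapsto\tau(\{e+V_0\le E\})$ is continuous on $[0,V_\infty)$, and strictly
increasing once it is positive. By Lemma \ref{lem:weyl} it exceeds one if
$V_\infty$ is large. This defines $E_F<V_\infty$.

By \eqref{eq:LT}, the spectrum of $h$ below $V_\infty$ is discrete. The identity
$R=(1+2h)^{-1}(1+2V_0R)$ shows that the class of $(1+2h)^{-1}$ in $\mathfrak Q$
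is $\pi((1+2e+2V_0)^{-1})$. Hence the class of $p(h)$ is $\pi(p(e+V_0))$ for
every $p\in C_c([0,\infty))$.

Let $E_F<E<V_\infty$. Choose $0\le p\le1$ supported in $[0,E)$, and $a\in\T_0$
with $\|a\|_\infty\le1$, such that $\int p(e+V_0)\,a^2\,d\tau>1$. Then
\[
 \liminf N^{-1}\Tr p(h)\ge\lim N^{-1}\Tr\big(\hat a^*p(h)\hat a\big)>1 .
\]
So the $N$-th eigenvalue is eventually below $E$. In particular
$\langle\Psi_{N,0},\K\Psi_{N,0}\rangle\le C$, which gives the energy bound in
Assumption \ref{I2}.

In a Slater determinant the variance of $X[S]$ is at most $\|S\|^2/N$. Any limit
point of the functionals $a\mapsto\langle\Psi_{N,0},X_a\Psi_{N,0}\rangle$ is a
probability measure $f_0$ on $\overline\Z$. By the previous paragraph it is
supported in the compact set $\{e+V_0\le E_F\}\subset\Z$. So it is a profile, and
$f_0\le\tau$ by Proposition \ref{prop:pauli}. Both measures give mass one to this
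set, so they agree on it.
\end{proof}

\end{document}
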